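# Matching in general graphs in O(log² n) space, and unique perfect matching in NC

Claude

*Autonomous unpublished manuscript*

**Abstract.** We isolate a perfect matching in an arbitrary graph using O(log² n) random bits and weights of O(log² n) bits. The previous bound for both was O(log³ n). It follows that maximum matching in general graphs is solvable in deterministic space O(log² n), and by circuits of depth O(log² n) and size n^{O(log n)}. We also show that testing whether a general graph has a unique perfect matching is in NC², which answers a question attributed to Lovász.

## 1. Introduction

### Previous results

A weight function *isolates* a family of matchings if exactly one member has minimum weight. An isolated perfect matching can be found by computing determinants [MVV].

Fenner, Gurjar and Thierauf [FGT] gave an isolating family for bipartite graphs whose size and weights are n^{O(log n)}. For general graphs, the best bound I know is n^{O(log² n)}, due to Svensson and Tarnawski [ST]. It gives depth and space O(log³ n).

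Chatterjee, Ghosh, Gurjar, Raj and Thierauf [CGGRT] recently put bipartite matching in NC. Their method computes noncommutative rank, which in general graphs measures only fractional matchings. General matching is also in catalytic logspace [CDKMS], a model with polynomially much borrowed memory.

Lovász asked whether uniqueness of a perfect matching can be tested in NC. The bipartite case was solved in [KVV]. The general case is recorded as open in [HMT] and [Ng], and the best bound I know for it is that of [ST].

### New results

**Theorem A.** For every even n there are nonnegative integer weight functions W_σ on the edges of K_n, indexed by strings σ of O(log² n) bits, with the following properties.

1. The weights are at most n^{O(log n)} and are computable in space O(log² n).
2. Let G be any graph on [n] that has a perfect matching, with arbitrary real edge costs. For at least a 1 − 1/n fraction of the strings σ, W_σ isolates the family of minimum-cost perfect matchings of G.

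**Corollary B.** In general graphs, one can find a maximum matching, or a minimum-cost perfect matching for polynomially bounded integer costs,

- by uniform circuits of depth O(log² n) and size n^{O(log n)}, and
- in deterministic space O(log² n).

The existence of a perfect matching can also be decided in RNC² with O(log² n) random bits.

Matching is NL-hard [CSV], so any asymptotic improvement of this space bound would improve Savitch's theorem.

**Theorem C.** Deciding whether a given matching of a general graph is maximum is in uniform AC¹. Deciding whether a general graph has exactly one perfect matching is in NC².

These results do not put general perfect matching in NC.

### Method and credit

Theorem A uses nonzero circulations, following the work of Datta, Kulkarni, Tewari and Vinodchandran [DKTV] on bipartite graphs of bounded genus, which builds on [DKR]. They cut the surface open into a disc and place weights where cycles cross its boundary. This forces cycles to have nonzero *circulation*, meaning alternating sum of weights. They remove non-orientability by passing to a double cover.

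We work without a surface. A spanning tree resembles the disc, and the non-tree edges resemble the glued sides. Nonzero circulations then destroy a constant fraction of the cycle space (Lemma 2). Odd cycles resemble one-sided curves, and a bipartite double cover lets us apply the same lemma to nested blossoms (Section 4). Theorem C uses a directed double cover.

Weighting in rounds and the girth argument come from [FGT]. Grouping tight odd sets by size into chains comes from [ST], where each of log n size scales takes log n rounds. Our main new ingredient is a potential under which all scales make progress in the same round.

We use the **Gallai–Edmonds theorem** [LP] in the following form. A graph is *factor-critical* if deleting any one vertex leaves a graph with a perfect matching. Every graph K has a vertex set X and a family 𝒞 of factor-critical components of K − X such that every maximum matching

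- matches X into distinct members of 𝒞,
- matches all but one vertex of each member of 𝒞 inside that member, and
- covers all vertices outside the members of 𝒞.

In particular, |𝒞| > |X| if K has no perfect matching. We also use that a factor-critical graph with more than one vertex is connected, non-bipartite and of minimum degree at least 2.

Auxiliary graphs may have parallel edges but no loops. Logarithms are binary, and h = ⌈log n⌉.

## 2. Nullity and circulations

For an edge set R of a graph Γ, let ν_Γ(R) be |R| minus the real rank of the columns R of the unsigned incidence matrix. Put ν(Γ) = ν_Γ(E(Γ)). We use three facts.

**(N1)** The nullity ν is additive over components and monotone in R. Adding one edge raises it by at most 1. A connected graph with e edges and v vertices has ν = e − v + 1 if it is bipartite, and ν = e − v otherwise.

**(N2)** Suppose Γ* is obtained from Γ by splitting vertices, creating k extra vertices in total. Then ν_{Γ*}(R) ≤ ν_Γ(R) ≤ ν_{Γ*}(R) + k. Indeed, a split replaces a row by several rows that sum to it.

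**(N3)** If J is a connected non-bipartite subgraph, then ν(Γ) ≥ ν(J) + ν(Γ/J). Here contraction deletes all edges inside V(J). Indeed, the incidence matrix of J has full row rank, so every kernel vector of Γ/J extends to one of Γ.

The *core* of Γ is the union of its subgraphs of minimum degree at least 2. Every kernel vector is supported on the core. A *branch vertex* is a vertex of degree at least 3 in the core. Let β(Γ) count the branch vertices, and put

μ(Γ) = ν(Γ) + β(Γ).

Within the core, Σ(deg − 2) = 2(e − v). Hence β ≤ 2ν and ν ≤ μ ≤ 3ν.

**Lemma 1.** Let Γ′ be obtained from Γ by keeping only the edges in R and then identifying some vertices, without creating loops. Suppose Γ − R has a subgraph J of minimum degree at least 2 that contains every vertex identified with another. Then

β(Γ′) ≤ β(Γ) and μ(Γ) − μ(Γ′) ≥ ν(Γ) − ν_Γ(R).

*Proof.* Let R₀ be the edge set of the core of Γ′. For a vertex x of that core, let k_x ≥ 1 count its preimages that meet R₀. Put k = Σ(k_x − 1). By (N2),

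ν(Γ′) ≤ ν_Γ(R₀) + k ≤ ν_Γ(R) + k.

The subgraph R₀ ∪ J has minimum degree at least 2, so it lies in the core of Γ. If x arose by identification, then all k_x of the preimages just counted are branch vertices of Γ. If x did not arise by identification and is a branch vertex of Γ′, then it is one of Γ. So β(Γ) ≥ β(Γ′) + k, and both claims follow. ∎

Now label each edge e of Γ by an integer linear form λ_e in a vector w of variables. Call the labelling *generic* if Γ has a forest T such that every edge e ∉ T has a *private variable*: one that has coefficient ±1 in λ_e and occurs in no other label.

An edge set R is *consistent at w* if there are reals t_v with

λ_e(w) = t_u + t_v for every edge e = uv in R.

Put ε = 1/256.

**Lemma 2.** For every generically labelled graph Γ there are at most |E(Γ)|¹³ integer linear forms, each having some coefficient ±1, with the following property. If none of them vanishes at w, then every R that is consistent at w satisfies ν_Γ(R) ≤ (1 − ε)ν(Γ).

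*Proof.* Treating components separately, assume that Γ is connected and ν = ν(Γ) ≥ 1. Extend T to a spanning tree. The number r of non-tree edges is ν or ν + 1.

Adding to R an edge that raises its rank preserves both consistency and nullity. Once R has the rank of E(Γ), it omits exactly ν − ν_Γ(R) edges. It therefore suffices to show that every assignment t violates at least εν of the edge equations.

Suppose the equations hold along a walk in T from o to u. Then

t_u = ±t_o + φ(w),  (1)

where φ is an integer combination of tree labels. The sign and φ depend only on the walk.

*Case r < 32.* One violated equation suffices. Suppose all equations hold, and fix a root o. By (1), each non-tree equation becomes ψ_e(w) = κ_e t_o. Here κ_e ∈ {0, ±2}, and ψ_e is λ_e plus a combination of tree labels.

If some κ_e = 0, choose the form ψ_e. Otherwise Γ is non-bipartite, so r ≥ 2, and we choose the sum or difference of two forms ψ_e that eliminates t_o. The chosen form has a coefficient ±1, and it vanishes if all equations hold.

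*Case r ≥ 32.* Walk around T, traversing each tree edge twice. List the 2r ends of non-tree edges in the order in which their vertices are first visited. Cut the list into consecutive blocks of 64 ends, the last possibly shorter. Each block P spans a segment of the walk, starting at a vertex o_P. Different segments share no step, so each tree edge lies in at most two segments.

Applying (1) along the segment from o_P gives each end in P a sign and a form φ. Number the two ends of each non-tree edge 1 and 2. Build a bipartite graph K on the triples (block, sign, number). Each non-tree edge e joins the triples of its two ends, and has label λ_e − φ₁ − φ₂. The graph K has r edges, maximum degree at most 64, and N = 4⌈r/32⌉ ≤ r/4 vertices.

Choose as forms the circulations of all cycles of K of length at most 2⌈log N⌉. There are at most 2N·64^{2⌈log N⌉} ≤ (2N)¹³ ≤ r¹³ of them. Each contains a private variable with coefficient ±1.

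Suppose t violates k equations of Γ. Give the vertex (P, ±, j) of K the value ±t_{o_P}. A violated tree edge spoils at most two blocks, so all but at most 128k equations of K hold.

A cycle of satisfied edges has circulation zero. So the satisfied edges contain no cycle of length at most 2⌈log N⌉. But any graph with N vertices and at least 2N edges contains such a cycle. Indeed, it has a subgraph of minimum degree at least 3, in which more than N non-backtracking walks of length ⌈log N⌉ leave each vertex.

Therefore r − 128k < 2N ≤ r/2, and k > r/256 ≥ εν. ∎

## 3. States

Let H be a graph, and let 𝓛 be a laminar family of odd proper subsets of V(H) that contains all singletons. Together with V(H), these sets form a rooted tree. For a non-leaf S, the *quotient* H_S has the children of S as its vertices. Its edges are the edges of H that join different children. An edge *crosses* a set if exactly one of its ends lies in the set.

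Let V = [n] with n even. A **state** is a pair (E, 𝓛) such that, for H = (V, E):

- H_V has a perfect matching;
- for every non-singleton S ∈ 𝓛, the quotient H_S is factor-critical and has no cut vertex.

Let 𝓜(E, 𝓛) be the set of perfect matchings in E that cross each member of 𝓛 exactly once.

These matchings have a recursive description. For u ∈ S ∈ 𝓛, define a family 𝓜(S, u) of perfect matchings of S − u. If S is a singleton, the family contains only the empty matching. Otherwise, let A be the child of S containing u. A member of 𝓜(S, u) is the union of

- a perfect matching N of H_S − A,
- a member of 𝓜(A, u), and
- for each other child B, a member of 𝓜(B, x), where x is the vertex of B covered by N.

The members of 𝓜(E, 𝓛) arise in the same way from perfect matchings of H_V. All these families are nonempty.

Given weights w, let π_S(u) be the minimum weight in 𝓜(S, u). For an edge uv of H_S whose ends lie in the children A and B, put

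ŵ(uv) = w(uv) + π_A(u) + π_B(v).

Then, for u in the child A of S ∈ 𝓛,

π_S(u) = π_A(u) + min{ ŵ(N) : N a perfect matching of H_S − A }.  (2)

The next lemma is a form of Edmonds' blossom duality [Ed]. Duals for factor-critical graphs go back to Gabow [Ga]. We include a proof.

**Lemma 3.** Let H have at least two vertices, and suppose it has a perfect matching or is factor-critical. Let c be real edge weights. Then there is a laminar family 𝓑 of odd proper subsets of V(H), containing the singletons, and there are reals z_B for B ∈ 𝓑, such that:

1. z_B > 0 whenever |B| > 1.
2. c(e) ≥ Σ_{B crossed by e} z_B for every edge e. Call e *tight* if equality holds.
3. In the tight subgraph, the quotient of every non-singleton B ∈ 𝓑 is factor-critical.
4. In the tight subgraph, the quotient K of V(H) has a perfect matching or is factor-critical, according to the parity of |V(H)|.

*Proof.* Call (𝓑, z) admissible if it satisfies 2 and 3, and z_B ≥ 0 whenever |B| > 1. The singletons with very negative values form an admissible pair.

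The sum Σz_B is bounded above on admissible pairs. If H has a perfect matching M, the sum is at most c(M). Otherwise, put Y_u = Σ_{B∋u} z_B. Some edge uv joins two different maximal members of 𝓑, so Y_u + Y_v ≤ c(uv). Say Y_u ≤ c(uv)/2. A perfect matching N of H − u then gives Σz_B ≤ c(N) + c(uv)/2.

The admissible pairs form a finite union of polyhedra, so the maximum of Σz_B is attained. From a maximizer, delete the non-singletons with z_B = 0. This preserves 3, because substituting a factor-critical graph for a vertex of a factor-critical graph gives a factor-critical graph.

Suppose 4 fails, and take the Gallai–Edmonds pair (X, 𝒞) of K. Then |𝒞| > |X|, and no member of 𝒞 is all of K. Raise z by a small amount on the union of each member of 𝒞, adding this set to 𝓑 if necessary. Lower z by the same amount on each member of X. Tight edges leaving a member of 𝒞 end in X, so the pair remains admissible. The sum has increased, a contradiction. ∎

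**Lemma 4 (refinement).** For every state (E, 𝓛) and all real weights w, there are a state (E′, 𝓛′) with E′ ⊆ E and 𝓛′ ⊇ 𝓛, and reals y_v and Z_S, such that:

(a) 𝓜(E′, 𝓛′) is the set of minimum-weight members of 𝓜(E, 𝓛).

(b) For uv ∈ E′, we have w(uv) = y_u + y_v + Z_S, where S is the smallest member of 𝓛′ ∪ {V} containing u and v.

(c) For every S ∈ 𝓛, the value y_u + π_S(u) is the same for all u ∈ S. Here π refers to the old state.

*Proof.* Apply Lemma 3 to every quotient H_S with weights ŵ, obtaining a family 𝓑_S and values z. Let E′ consist of all tight edges. Let 𝓛′ consist of the members of all the 𝓑_S, viewed as subsets of V. Put

ζ_S = Σ_{B∈𝓑_S} z_B, and Y_A = Σ_{B∈𝓑_S, B∋A} z_B for each child A of S.

For S ≠ V, every perfect matching N of H_S − A has ŵ(N) ≥ ζ_S − Y_A. Equality holds exactly when N is tight, crosses each B ∌ A once, and crosses no B ∋ A. Such an N exists, by properties 3 and 4 and the recursive construction above. Likewise, the minimum perfect matchings of H_V are the tight ones that cross every B ∈ 𝓑_V once.

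The recursive description of 𝓜(E, 𝓛) now gives (a). Also, (2) becomes

π_S(u) = π_A(u) + ζ_S − Y_A.

Set η_V = 0, and set η_A = η_S − ζ_S + Y_A for each child A of S in the old tree. Put y_u = η_{{u}}. By induction from the leaves, y_u + π_S(u) = η_S for all u ∈ S ∈ 𝓛. This is (c).

For a tight edge uv of H_S joining the children A and A*, substitution gives

w(uv) = y_u + y_v − 2(η_S − ζ_S) − 2 Σ_{B∈𝓑_S, B∋A, B∋A*} z_B.

The last two terms depend only on the smallest member of 𝓛′ ∪ {V} containing u and v. This is (b).

It remains to remove cut vertices. Suppose the new quotient J of some S ∈ 𝓛′ has a cut vertex x, and let Q be a component of J − x. All components of J − x are even. So for A ≠ x, every perfect matching of J − A matches x into the component containing A.

It follows that J[Q ∪ {x}] and J − Q are factor-critical. It also follows that every member of 𝓜(E′, 𝓛′) crosses the union S* of the children in Q ∪ {x} exactly once. Add S* to 𝓛′ and put Z_{S*} = Z_S. This preserves (a)–(c). Repeat until no cut vertex remains. ∎

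For a non-singleton S ∈ 𝓛, put d_S = |E(H_S)| − |V(H_S)| = ν(H_S). Put d_S = 0 for singletons. Let D_S be the sum of d_T over all T ∈ 𝓛 with T ⊆ S.

The next lemma says that a set with small D_S behaves like a small number of ordinary vertices.

**Lemma 5 (classes).** Every S ∈ 𝓛 has a partition into at most 1 + 12D_S *classes*, and integer linear forms ρ_u (u ∈ S) in the weights of the edges inside S, with the following property. For every w, the value π_S(u) − ρ_u(w) is constant on each class.

Consequently, in Lemma 4, y_u + ρ_u(w) is constant on each class.

*Proof.* Call S *rigid* if D_S = 0. All quotients within a rigid set are odd cycles. So each 𝓜(S, u) has one member, π_S(u) is a linear form, and one class suffices.

For non-rigid S, we show by induction that 12D_S − 4 classes suffice. Let q be the number of non-rigid children.

Suppose first that d_S = 0 and q = 1, and let A be the non-rigid child. Since H_S is an odd cycle, the matching N in (2) is forced. So π_S(u) is a linear form plus π_A(u*), where u* ∈ A depends only on u. Classify u by the class of u*. Since D_S = D_A, the bound holds.

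Otherwise d_S ≥ 1 or q ≥ 2. Mark the children that are non-rigid or have degree at least 3 in H_S. At most 2d_S children have degree at least 3. The edges of H_S split into paths with marked ends and unmarked interiors. The number of these paths is d_S plus the number of marked children, which is at most q + 3d_S.

Keep the classes and forms of each marked child A. This is valid because, by (2), π_S − π_A is constant on A.

Now let u lie in the j-th interior child of one of the paths. Deleting that child forces which edges of the path belong to N. Whether the first and last edges of the path are used depends only on the parity of j. So does the graph that remains to be matched. The interior children are rigid. Hence π_S(u) is a linear form plus a quantity that depends only on w, the path and the parity of j. Two classes per path therefore suffice.

The total number of classes is at most

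[12(D_S − d_S) − 4q] + 2d_S + 2(q + 3d_S) = 12D_S − 2q − 4d_S ≤ 12D_S − 4. ∎

## 4. The potential

Fix a state. We define two graphs for each size scale.

### The graph between atoms

For 0 ≤ i ≤ h, the *i-atoms* are the maximal members of 𝓛 of size at most 2^i. They partition V.

Let G_i be the graph on the i-atoms whose edges are the edges of E joining two different i-atoms with the same parent. Equivalently, these are the edges that join different i-atoms and cross no member of 𝓛 larger than 2^i. Put g_i = ν(G_i). Note that G_h = H_V.

### The double cover of a chain

For i ≥ 1, call S ∈ 𝓛 *i-medium* if 2^{i−1} < |S| ≤ 2^i. Put

δ_i = Σ_{S i-medium} d_S, δ₀ = 0, a_i = δ₀ + … + δ_i.

Thus a_i is the sum of D_A over the i-atoms A.

An i-medium set U cannot contain two disjoint i-medium sets. So the i-medium sets inside U form a chain S₁ ⊂ … ⊂ S_ℓ = U. Each (i−1)-atom inside U has some S_j as its parent, and we call j its *height*.

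Define a bipartite graph Γ(U) with two vertices A⁺ and A⁻ for each (i−1)-atom A inside U. An edge of E joining distinct such atoms A and B gives

- the two *flat* edges A⁺B⁻ and B⁺A⁻, if the heights are equal;
- the single *down* edge A⁺B⁻, if A is higher than B.

Let Q_j be the subgraph of G_{i−1} on the atoms of height j. The flat edges at height j form the bipartite double cover of Q_j. Let Γ⁰(U) consist of all down edges, together with a spanning tree of each component of each of these covers. Put

χ(U) = |E(Γ(U))| − |V(Γ(U))| and γ(U) = χ(U) + β(Γ(U)).

**Lemma 6.**

(a) Γ(U) and Γ⁰(U) are connected. In particular, γ(U) = μ(Γ(U)) − 1.

(b) Σ_j d_{S_j} ≤ γ(U) ≤ 6 Σ_j d_{S_j}.

(c) γ(U) ≤ γ(S_k) + 6 Σ_{j>k} d_{S_j} for every k.

(d) ν(Γ⁰(U)) = Σ_j (d_{S_j} − ν(Q_j)).

*Proof.* We have Q₁ = H_{S₁}, and Q_j = H_{S_j} − S_{j−1} for j ≥ 2. Each Q_j is connected, because these quotients have no cut vertex. Its double cover has c_j components, where c_j = 2 if Q_j is bipartite and c_j = 1 otherwise. In particular, c₁ = 1.

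If j ≥ 2 and Q_j is bipartite, then S_{j−1} has neighbours on both sides of Q_j, since H_{S_j} is not bipartite. So for every j ≥ 2, each component of the cover of Q_j has a down edge to a lower height. This proves (a).

Let Q_j have q_j vertices and f_j edges, and let r_j count the down edges from height j. Height j contributes 2f_j + r_j − 2q_j to χ(U). For j = 1, this is 2d_{S₁}. For j ≥ 2, we have d_{S_j} = f_j + r_j − q_j − 1 and r_j ≥ 2, so the contribution is

d_{S_j} + (f_j − q_j + 1) = 2d_{S_j} + 2 − r_j.

This lies between d_{S_j} and 2d_{S_j}.

In particular χ(U) ≥ 0. Since Γ(U) is connected, the sum of deg − 2 over its core is 2χ(U). So β(Γ(U)) ≤ 2χ(U), which gives (b).

The core of Γ(S_k) lies in the core of Γ(U), and each additional branch vertex raises the sum of deg − 2 by at least 1. So β grows by at most 2(χ(U) − χ(S_k)), which gives (c).

Finally, contracting the chosen trees shows that ν(Γ⁰(U)) = Σ_{j≥2}(r_j − c_j). Since ν(Q_j) = f_j − q_j + c_j − 1, each term equals d_{S_j} − ν(Q_j). Also d_{S₁} = ν(Q₁). This gives (d). ∎

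Let Γ_i and Γ_i⁰ be the disjoint unions of Γ(U) and Γ⁰(U) over the maximal i-medium sets U. Let γ_i be the sum of γ(U) over these sets. For i = 0, the graphs are empty and γ₀ = 0. Define

Φ_i = 7μ(G_i) + γ_i.

By Lemma 6(b),

g_i + δ_i ≤ Φ_i ≤ 21(g_i + δ_i).  (3)

### The effect of one refinement

Apply Lemma 4 with weights w. Primes refer to the new state.

Each new i-atom is a union of old i-atoms. By the second description of G_i, every edge of G_i′ is an edge of G_i. Let R_i ⊆ E(G_i) be the set of these surviving edges.

An edge of Γ(U) can be described as an edge of E inside U with ordered ends (u, v), subject to two conditions: u and v lie in different (i−1)-atoms, and every i-medium set containing u contains v. Enlarging 𝓛 only strengthens these conditions. So for an old maximal i-medium set U, every edge of Γ′(U) is an edge of Γ(U). Let R_i* ⊆ E(Γ_i) be the set of these surviving edges, over all such U. Put

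α_i = g_i − ν_{G_i}(R_i) ≥ 0 and α_i* = ν(Γ_i) − ν_{Γ_i}(R_i*) ≥ 0.

**Lemma 7.** Φ_i − Φ_i′ ≥ α_i + α_i*.

*Proof.* Consider a new i-atom X that contains more than one old i-atom. The edges of E′ inside X that join different old atoms belong to G_i but not to R_i. They give each old atom in X degree at least 2, because that atom is a vertex of the factor-critical quotient of its new parent. So Lemma 1 applies, and gives

μ(G_i) − μ(G_i′) ≥ α_i and μ(G_i) − μ(G_i′) ≥ g_i − g_i′.  (4)

This settles i = 0. Assume i ≥ 1.

For an old maximal i-medium set U, the graph Γ′(U) arises from the surviving edges of Γ(U) as follows. Inside each new (i−1)-atom, identify all the plus vertices, and identify all the minus vertices. Take the subgraphs from the first paragraph, at scale i − 1. Their double covers consist of non-surviving flat edges and have minimum degree at least 2. So Lemmas 1 and 6(a) give

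Σ_U (γ(U) − γ′(U)) ≥ α_i*.  (5)

It remains to account for new medium sets outside the old ones. Let 𝓝 consist of the members of 𝓛′ that have size at most 2^i and lie in no old i-atom. Starting from G_i, contract their new quotients from the smallest upwards. The result contains G_i′ as a subgraph. By (N3),

Σ_{S∈𝓝} d_S′ ≤ g_i − g_i′.

A new maximal i-medium set contains at most one old maximal i-medium set. Apply Lemma 6(c) to it if it contains one, and Lemma 6(b) otherwise. This gives

γ_i′ ≤ Σ_U γ′(U) + 6(g_i − g_i′).  (6)

By (4), 7(μ(G_i) − μ(G_i′)) ≥ α_i + 6(g_i − g_i′). Combining this with (5) and (6) proves the lemma. ∎

**Lemma 8.** For every state there are at most 2n²⁷ integer linear forms, each having some coefficient ±1, with the following property. If none of them vanishes at w, then

α_i ≥ εg_i − 12a_i for 0 ≤ i ≤ h,

α_i* ≥ εδ_i − g_{i−1} − 24a_{i−1} for 1 ≤ i ≤ h.

*Proof.* We apply Lemma 2 to 2h + 1 ≤ 2n labelled graphs. Each has at most n² edges and depends only on the old state. Let P_j(u) denote the parent, in the new state, of the new j-atom containing u. It is constant on each old j-atom.

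*First inequality.* Split each vertex of G_i into its classes from Lemma 5, attaching each edge to the classes of its ends. This creates at most 12a_i extra vertices. Label the edge uv by

λ_{uv} = w(uv) + ρ_u + ρ_v.  (7)

The forms ρ involve only edges inside atoms. So w(uv) is a private variable, and the labelling is generic.

For uv ∈ R_i, the set S in Lemma 4(b) is P_i(u) = P_i(v). Give the class of u the value

y_u + ρ_u(w) + Z_{P_i(u)}/2.

This is well defined by Lemma 5, and it shows that R_i is consistent. Lemma 2 and (N2) give ν_{G_i}(R_i) ≤ (1 − ε)g_i + 12a_i, as required.

*Second inequality.* Split each vertex A⁺ and A⁻ of Γ_i⁰ into the classes of the (i−1)-atom A. This creates at most 24a_{i−1} extra vertices. Use the labels (7), now with the forms of the (i−1)-atoms. The flat edges of Γ_i⁰ still form a forest, and each down edge has the private variable w(uv). So the labelling is generic.

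For an edge of R_i* with ordered ends (u, v), the set S in Lemma 4(b) is P_{i−1}(u). Give the two copies of the class of u the values

y_u + ρ_u(w) + Z_{P_{i−1}(u)} (plus copy) and y_u + ρ_u(w) (minus copy).

These values show that R_i* ∩ E(Γ_i⁰) is consistent. By Lemma 2 and (N2), its nullity in Γ_i is at most (1 − ε)ν(Γ_i⁰) + 24a_{i−1}.

By Lemma 6(a), exactly ν(Γ_i) − ν(Γ_i⁰) edges of Γ_i lie outside Γ_i⁰. Each adds at most 1 to the nullity. Hence

α_i* ≥ εν(Γ_i⁰) − 24a_{i−1}.

The graphs Q_j are distinct components of G_{i−1}. So Lemma 6(d) gives ν(Γ_i⁰) ≥ δ_i − g_{i−1}, which completes the proof. ∎

Put θ = ε²/504 and Λ = 1 + ⌈50/θ⌉. The **potential** of a state is the nonnegative integer

Φ = Σ_{i=0}^{h} Λ^{h−i} Φ_i.

**Proposition 9.**

1. Every state has Φ ≤ n^{O(1)}.
2. If Φ = 0, then 𝓜(E, 𝓛) has exactly one member.
3. If no form of Lemma 8 vanishes at w, then Φ′ ≤ (1 − θ/2)Φ.

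*Proof.* Part 1 follows from (3), since g_i, δ_i ≤ n² and Λ is a constant.

If Φ = 0, then every member of 𝓛 is rigid and ν(H_V) = 0. Two perfect matchings of H_V would differ by a nonzero kernel vector. So H_V has only one, and it extends uniquely. This proves part 2.

For part 3, put Ψ_i = Σ_{j<i} Φ_j. By (3), g_{i−1} + a_{i−1} ≤ Ψ_i for i ≥ 1. So for all i ≥ 0, Lemma 8 gives

α_i ≥ εg_i − 12δ_i − 12Ψ_i and α_i* ≥ εδ_i − 24Ψ_i.

Using Lemma 7, α_i ≥ 0 and (3), we get

Φ_i − Φ_i′ ≥ (ε/24)α_i + α_i* ≥ (ε²/24)(g_i + δ_i) − 25Ψ_i ≥ θΦ_i − 25Ψ_i.

Multiply by Λ^{h−i} and sum over i. Since Σ_i Λ^{h−i}Ψ_i ≤ Φ/(Λ − 1) ≤ θΦ/50, we obtain Φ − Φ′ ≥ θΦ/2. ∎

## 5. Proofs of Theorem A and Corollary B

**Proof of Theorem A.** Choose τ = O(log n) so that (1 − θ/2)^τ Φ < 1 for every state. Let s be the least power of two with s ≥ τn³⁰, and let p be the least prime above s. Number the edges of K_n as e₁, …, e_m. For x ∈ {0, …, s − 1}, put

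w_x(e_j) = x^j mod p.

For σ = (x₁, …, x_τ), define

W_σ = Σ_{t=1}^{τ} (np)^{τ−t} w_{x_t}.

The bounds on seed length, weights and space are immediate. Every matching has w_x-weight less than np. So minimizing W_σ means minimizing w_{x₁}, then w_{x₂}, and so on.

Start with the state consisting of E(G) and the singletons. Refine it by the given costs, and then by w_{x₁}, …, w_{x_τ}, making the choices in Lemma 4 by any fixed rule. By Lemma 4(a), the matchings of the final state are exactly the minimum-cost perfect matchings of least W_σ-weight.

The state before round t is independent of x_t. Each of its forms from Lemma 8, evaluated at w_x, is congruent modulo p to a nonzero polynomial in x of degree at most m. So the probability that one of them vanishes at w_{x_t} is at most

2n²⁷m/s ≤ 1/(τn).

With probability at least 1 − 1/n, this happens in no round. Proposition 9 then shows that the final potential is zero and that exactly one matching remains. ∎

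**Proof of Corollary B.** We follow [MVV]. Shift the costs c to be nonnegative, and put ω = (np)^τ c + W_σ. Let f_G(ξ) be the determinant of the skew-symmetric matrix with entries ±ξ^{ω(e)} on the edges of G. It is the square of the Pfaffian, which is a signed sum over perfect matchings.

Suppose ω isolates M. Then, over any field, the lowest term of f_G is ξ^{2ω(M)}. An edge e belongs to M exactly when this term is absent from f_{G−e}.

Choose a prime q = n^{O(log n)} with q − 1 larger than every possible degree. Over 𝔽_q, the coefficient of ξ^k in f_G is

−Σ_{ξ≠0} ξ^{−k} f_G(ξ).

The necessary tables of powers do not depend on the input. They can be generated in space O(log² n) and built into the circuit. Each evaluation is an n × n determinant with O(log² n)-bit entries, which is in NC² [Be]. The sum has depth O(log q) = O(log² n).

Run all seeds in parallel, discard the outputs that are not perfect matchings, and return a cheapest remaining one. This circuit has depth O(log² n) and size n^{O(log n)}, and it is constructible in space O(log² n). Depth-first evaluation takes space O(log² n) [Bo].

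For maximum matching, try every size k in parallel. The graph G has a matching of size k exactly when adding n − 2k new vertices, each joined to all old vertices, gives a graph with a perfect matching.

For the randomized test, choose σ at random and use the entries ±∏_t ξ_t^{w_{x_t}(e)}. If W_σ is isolating, the determinant is a nonzero polynomial in τ variables of total degree at most npτ. Evaluate it at a random point over a sufficiently large prime field of polynomial size. By the Schwartz–Zippel lemma, O(log² n) random bits suffice in total. ∎

## 6. Proof of Theorem C

Let M be a matching of G. Write v̄ for the mate of v, and put v̄ = v if v is exposed. Form a digraph on V(G) with arcs u → v̄ and v → ū for every edge uv ∉ M. This is the directed double cover: the two ends of a matching edge represent the two directions in which it can be traversed.

Call a directed path *regular* if it does not contain both ends of any edge of M. An augmenting path gives a regular path between two distinct exposed vertices.

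Regularity is a global condition. We test a relaxation that remembers only two forbidden vertices at a time. For vertices a, b and vertex sets F with |F| ≤ 2, we define predicates P_j(a, b, F). For any vertex set F, let Q_j(a, b, F) mean that P_j(a, b, F₀) holds for all F₀ ⊆ F with |F₀| ≤ 2.

- P₀(a, b, F) holds if a, b ∉ F, and either a = b or a → b is an arc.
- P_{j+1}(a, b, F) holds if there is a vertex z such that both of the following hold:
  1. Q_j(a, z, F) and Q_j(z, b, F);
  2. for every matched vertex x, either Q_j(a, z, F ∪ {x}) or Q_j(z, b, F ∪ {x̄}).

There are polynomially many predicates. Those at level j + 1 are computed from those at level j in constant depth with unbounded fan-in. So level h is computable in uniform AC¹.

**Lemma 10.** M is not maximum if and only if P_h(s, t, ∅) holds for some distinct exposed vertices s and t.

*Proof.* Suppose a regular path from a to b has length at most 2^j and avoids F. We claim that Q_j(a, b, F) holds. This follows by induction, taking z to be a middle vertex. Both halves are regular, and if the first half contains x, then the second avoids x̄. A matching that is not maximum has an augmenting path, so one direction follows.

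Conversely, suppose M is maximum, and let (X, 𝒞) be the Gallai–Edmonds pair of G. Each C ∈ 𝒞 has exactly one vertex that is not matched inside C, called its *base*. If the base is a matched vertex x, put in(C) = {x} and out(C) = {x̄}. If the base is exposed, let both sets be empty. For a vertex b, put in(b) = in(C) if b ∈ C ∈ 𝒞, and in(b) = ∅ otherwise.

*Claim.* If a ∈ C ∈ 𝒞, b ∉ C and F ⊇ out(C) ∪ in(b), then Q_j(a, b, F) is false for every j.

We use induction on j. It suffices to show that P_j(a, b, F) is false for F = out(C) ∪ in(b), a set of size at most 2.

For j = 0, an arc a → b comes from an edge av with b = v̄ and v ∈ C ∪ X. If v ∈ C, then b ∉ C forces v to be the matched base of C, so b ∈ out(C). If v ∈ X, then b is a matched base, so b ∈ in(b). In both cases b ∈ F.

For the inductive step, consider any proposed vertex z.

- If z ∈ C, then Q_j(z, b, F) is false.
- If z ∉ C and in(z) ⊆ F, then Q_j(a, z, F) is false.
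- Otherwise, z lies in some C* ∈ 𝒞, different from C, with a matched base x ∉ F. Then b ∉ C*, since in(b) ⊆ F. By induction, both Q_j(a, z, F ∪ {x}) and Q_j(z, b, F ∪ {x̄}) are false.

This proves the claim. Distinct exposed vertices s and t are the bases of different members of 𝒞. So the claim applies to them with F = ∅. ∎

This proves the first statement of Theorem C.

For the second statement, let A_G be the skew-symmetric adjacency matrix of G, with +1 above the diagonal at each edge. Compute in NC² the set

M = { e ∈ E(G) : det A_{G−e} = 0 }.

Suppose G has exactly one perfect matching. By the Pfaffian expansion, det A_{G−e} is 0 if e lies in that matching and 1 otherwise. So M is that matching. Finding the matching under this promise is a known step [RV].

Reject unless M is a perfect matching. If it is, then it is the only one exactly when, for every e ∈ M, the matching M − e is maximum in G − e. These tests run in parallel by Lemma 10. ∎

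## References

- [Be] S. Berkowitz. On computing the determinant in small parallel time using a small number of processors. *Inform. Process. Lett.*, 1984.
- [Bo] A. Borodin. On relating time and space to size and depth. *SIAM J. Comput.*, 1977.
- [CDKMS] S. Chakraborty, S. Datta, A. Kusre, P. Mukhopadhyay, A. Sinhababu. Maximum matching and related problems in catalytic logspace. arXiv:2604.24275.
- [CGGRT] A. Chatterjee, S. Ghosh, R. Gurjar, R. Raj, T. Thierauf. Bipartite matching is in NC. ECCC TR26-100, 2026.
- [CSV] A. Chandra, L. Stockmeyer, U. Vishkin. Constant depth reducibility. *SIAM J. Comput.*, 1984.
- [DKR] S. Datta, R. Kulkarni, S. Roy. Deterministically isolating a perfect matching in bipartite planar graphs. arXiv:0802.2850.
- [DKTV] S. Datta, R. Kulkarni, R. Tewari, N. V. Vinodchandran. Space complexity of perfect matching in bounded genus bipartite graphs. arXiv:1004.5080.
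- [Ed] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards*, 1965.
- [FGT] S. Fenner, R. Gurjar, T. Thierauf. Bipartite perfect matching is in quasi-NC. arXiv:1601.06319.
- [Ga] H. Gabow. A scaling algorithm for weighted matching on general graphs. FOCS 1985.
- [HMT] T. M. Hoang, M. Mahajan, T. Thierauf. On the bipartite unique perfect matching problem. ICALP 2006.
- [KVV] D. Kozen, U. Vazirani, V. Vazirani. NC algorithms for comparability graphs, interval graphs, and testing for unique perfect matching. FSTTCS 1985.
- [LP] L. Lovász, M. Plummer. *Matching Theory*. North-Holland, 1986.
- [MVV] K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. *Combinatorica*, 1987.
- [Ng] L. T. D. Nguyễn. Unique perfect matchings, forbidden transitions and proof nets for linear logic with Mix. *Log. Methods Comput. Sci.*, 2020.
- [RV] M. Rabin, V. Vazirani. Maximum matchings in general graphs through randomization. *J. Algorithms*, 1989.
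- [ST] O. Svensson, J. Tarnawski. The matching problem in general graphs is in quasi-NC. FOCS 2017. arXiv:1704.01929.
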